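\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\Ler}{\mathbb P}
\newcommand{\Dl}{\mathcal D}
\newcommand{\Nl}{\mathcal N}
\newcommand{\Sl}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Gd}{\Gamma_{\rm D}}
\newcommand{\Gn}{\Gamma_{\rm N}}
\newcommand{\Gf}{\Gamma_{\rm F}}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title[No causal selection for Navier-Stokes]{Non-convergence of variational and causal approximations for incompressible Navier-Stokes}
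\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leray-Hopf solutions of the Navier-Stokes system are constructed as limits of subsequences of approximations. We show that the passage to a subsequence cannot be avoided. In an arbitrary three-dimensional domain we construct a random body force, smooth for positive times and of scale-critical size at time zero, such that no Leray-Hopf solution starting from rest depends causally and measurably on the force. Hence every causal approximation scheme fails, almost surely, to converge to a Leray-Hopf solution. The minimizers of the Weighted Inertia-Dissipation-Energy (WIDE) functionals of Bathory and Stefanelli, which are not causal, fail to converge as well. The proof uses no unstable vortex. It rests on the fact that prescribed vibrations can imitate every compact linear feedback, for all Leray-Hopf solutions at once.
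\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question whether a regularization, variational or not, can single out one Leray-Hopf solution of the incompressible Navier-Stokes system.

We consider a Newtonian fluid which fills an open set $\Omega\subset\R^3$, is initially at rest, and is driven by a body force $f$:
\begin{equation}\label{NS}
\di u=0,\qquad \partial_tu+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad u(0)=0.
\end{equation}
Following Ortiz, Schmidt, and Stefanelli \cite{OSS}, Bathory and Stefanelli \cite{BS} approximate \eqref{NS} by minimizing over entire trajectories the \emph{Weighted Inertia-Dissipation-Energy} (WIDE) functionals
\begin{multline}\label{I}
I_\eps(v)=\int_0^\infty e^{-t/\eps}\Big(\frac\eps2\int_\Omega|\partial_tv+\rot v\times v|^2+\int_\Omega|\D v|^2\\
+\frac\rho2\int_{\Gn}|v|^2+\eps\Sl(v)-\int_\Omega f\cdot v\Big)\dd t.
\end{multline}
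Here $\D v$ is the symmetric gradient, $\Gn$ is a wall with friction, and $\Sl$ is a stabilization. They show that the minimization selects boundary conditions at the outlets, and that the minimizers converge to a weak solution as $\eps\to0_+$, \emph{up to subsequences}. Leray-Hopf solutions of \eqref{NS} need not be unique \cite{ABC}. One may therefore hope that the minimization also selects the solution, that is, that the whole family converges. The same hope can be attached to Leray's mollification, to the Galerkin method, or to any numerical scheme.

We prove that this is not the case, and that the reason lies in the equation rather than in the approximation. Call a rule $f\mapsto u$ \emph{causal} if it is measurable and the restriction of $u$ to $(0,t)$ depends only on the restriction of $f$ to $(0,t)$. We construct a probability measure on forces such that
\begin{center}
\emph{for every causal rule and almost every $f$, the output of the rule\\ is not a Leray-Hopf solution of \eqref{NS}.}
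\end{center}
Limits of causal rules are causal, so no causal scheme converges. The WIDE minimizers do depend on the future, but too weakly to escape this conclusion.

The mechanism is the following. The force acts in stages, the $n$-th of which occupies a time interval $[t_n,t_{n-1}]$ with $t_n\simeq4^{-n}$ and a ball of radius of order $2^{-n}$. This stage depends on a random number $\theta_n\in[-\frac12,\frac12]$ and on a random sign $\sigma_n$. It is designed so that a certain rescaled average $y_n$ of $u(t_n)$ obeys
\begin{equation}\label{rec}
\big|y_{n-1}-\sigma_n\,h(y_n+\theta_n)\big|\le\tfrac14
\end{equation}
for \emph{every} Leray-Hopf solution, where $h$ is a continuous approximation of the sign function. The fluid thus stores one bit, and each stage multiplies this bit by $\sigma_n$. There is no first stage, and the bit would have to be the product of infinitely many independent signs. No measurable function has this property.

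Section~\ref{sec:phy} discusses the background and the ideas on which we build. Section~\ref{sec:tech} contains the definitions. The main result, Theorem~\ref{T}, is stated and commented on in Section~\ref{sec:main}, and it is proved in Section~\ref{sec:proof}.

\section{Physical motivation}\label{sec:phy}

\subsection{The problem of selection}

Following a scenario of Jia and \v Sver\'ak \cite{JS}, and using Vishik's unstable vortex, Albritton, Bru\'e, and Colombo \cite{ABC} found two Leray-Hopf solutions of \eqref{NS} with the same self-similar force. Their result extends to bounded domains \cite{ABC2} and to stochastic equations \cite{HZZ}. A computer-assisted proof of non-uniqueness without force has been announced by Hou, Wang, and Yang \cite{HWY}. For the recent construction by OpenAI of singularities under smooth forcing we refer to the account in \cite{LR}.

Non-uniqueness alone does not destroy determinism, since a small-scale regularization might always prefer one solution. The examples above exhibit some solutions, but they do not describe all of them, and so they leave this possibility open. Abstract selections do exist \cite{CK,FR}. The deterministic ones optimize functionals of the whole future, and the Markov ones select a law rather than a path. For passive transport, several regularizations are known not to select \cite{CCS,CoCS}. For Leray-Hopf solutions we know of no earlier result that excludes a causal selection.

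\subsection{The WIDE functional and causality}

The WIDE approach to equations with inertia goes back to De Giorgi \cite{DG}. For semilinear waves he conjectured that the minimizers have a limit which solves the equation, and Serra and Tilli \cite{ST} proved this up to subsequences. The results for fluids \cite{OSS,BS,LSS} also concern subsequences. A minimizer of $I_\eps$ anticipates the force over a horizon of order $\eps$, and causality is expected to return as $\eps\to0_+$. We show that it does return whenever the minimizers converge. For our forces this is exactly what prevents convergence.

\subsection{Feedback produced by vibrations}

A force that knew the state of the fluid could impose \eqref{rec} at once. Ours has to be fixed in advance. We obtain the missing feedback from the convective term: two fast vibrations in distant regions, out of phase with each other, act on average as the commutator of the corresponding linearized operators. The pressure makes this commutator nonzero, and the separation makes it compact.

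Producing commutators by fast oscillations is a classical device of control theory \cite{KJ,Mee}. It is related to the anisotropic kinetic alpha effect \cite{FSS}. The use of Lie extensions for fluids is due to Agrachev and Sarychev \cite{AS}, see also \cite{Shi}, and the steering of many states by one control is studied in \cite{AS2}. The idea of making a fluid operate as a machine that passes a signal from scale to scale is Tao's \cite{Tao}. What we add is a control of \emph{all} weak solutions by one force, in the true Navier-Stokes system.

\subsection{Interpretation of \eqref{rec}}

Once $|y_n|\geq\frac34$, the signs $s_n$ of $y_n$ obey $s_{n-1}=\sigma_ns_n$. This is the two-valued form of Tsirelson's equation \cite{Tsi,Yor}, the standard example of a stochastic equation without strong solutions. The numbers $\theta_n$ have a different purpose. They prevent a solution from hiding at the threshold of $h$, which it could do only by knowing them in advance.

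\section{Technical assumptions \& definitions}\label{sec:tech}

We write $(\cdot,\cdot)$ and $\norm\cdot$ for the scalar product and the norm of $L^2$, and $C_w$ for spaces of weakly continuous functions. Without loss of generality, $0\in\Omega$.

\subsection{Leray-Hopf solutions}

A \emph{Leray-Hopf solution} of \eqref{NS} on $[0,T]$ is a solenoidal field $u\in C_w([0,T];L^2(\Omega))$ with $\D u\in L^2((0,T)\times\Omega)$ which satisfies the momentum equation against solenoidal test functions in $C_c^\infty((0,T)\times\Omega)$, and
\begin{equation}\label{EI}
\tfrac12\norm{u(t)}^2\le E(t)\coloneqq\int_0^t\big((f,u)-2\norm{\D u}^2\big)\quad\text{for all }t\in[0,T].
\end{equation}
We impose no boundary condition, and we require the energy inequality only from time zero. The class thus contains the usual Leray-Hopf solutions for no-slip, for Navier slip, and for the outflow condition of \cite{BS}, with homogeneous data.

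\subsection{Random forces and causal rules}

Let $\omega=(\omega_n)_{n\in\N}$, $\omega_n=(\theta_n,\sigma_n)$, where $\theta_n$ is uniformly distributed in $[-\frac12,\frac12]$, $\sigma_n$ is uniformly distributed in $\{-1,1\}$, and all these variables are independent. Their joint law is $\Prob$, and $\omega_{>n}\coloneqq(\omega_k)_{k>n}$.

Given a random force $f_\omega$, a \emph{causal rule} assigns to each $\omega$ a vector-valued distribution $u_\omega$ on $(0,\infty)\times\Omega$ in such a way that, for every $t>0$ and $\varphi\in C_c^\infty((0,t)\times\Omega)$, the number $\langle u_\omega,\varphi\rangle$ is measurable with respect to the $\sigma$-algebra generated by $f_\omega|_{(0,t)\times\Omega}$. Any well-posed regularization of \eqref{NS} which is solved forward in time defines a causal rule.

\subsection{The setting of the WIDE functional}

For the statement on $I_\eps$ we adopt the framework of \cite{BS} with homogeneous data:
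\begin{equation}\label{H}\tag{H}
\left.\parbox{0.83\textwidth}{$\Omega$ is a bounded Lipschitz domain whose boundary is divided, as in \cite[Sect.~3.2]{BS}, into a Dirichlet part $\Gd$, walls $\Gn$, and outlets $\Gf^i$, with $|\Gd|+|\Gn|>0$.}\ \right\}
\end{equation}
Let $V^p$ be the closure in $W^{1,p}(\Omega)$ of the smooth solenoidal fields which vanish on $\Gd$, are tangent to $\Gn$, and have zero flux through each $\Gf^i$. The Korn-Poincar\'e inequality
\[
\norm v_{1,p}^p\le c_p[v]_p^p,\qquad[v]_p^p\coloneqq\int_\Omega|\D v|^p+\int_{\Gn}|v|^p,
\]
holds on $V^p$. We fix $\rho>0$, $4<q\le6$, $\kappa_4>c_4/4$, $\kappa_q>0$, and set $\Sl(v)\coloneqq\frac{\kappa_4}4[v]_4^4+\frac{\kappa_q}q[v]_q^q$. The functional $I_\eps$ is minimized among all $v\in L^q_{\rm loc}([0,\infty);V^q)$ with $\partial_tv\in L^2_{\rm loc}([0,\infty);L^2)$ and $v(0)=0$.

\subsection{Flows in the whole space}

Let $H$, $H^s$, and $\Dl$ be the spaces of solenoidal fields in $L^2(\R^3)$, $W^{s,2}(\R^3)$, and $C_c^\infty(\R^3)$, and let $\Ler$ be the Leray projection. With $\xi\odot w\coloneqq\xi\otimes w+w\otimes\xi$ we put, for $\xi\in\Dl$,
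\[
B(w)\coloneqq\Ler\di(w\otimes w),\qquad L_\xi w\coloneqq\Ler\di(\xi\odot w),\qquad D_\xi w\coloneqq\Ler\big((\D\xi)w\big).
\]
The operator $D_\xi$ is bounded on $H$ and on $H^1$, and it is the symmetric part of $L_\xi$:
\begin{equation}\label{sym}
(L_\xi w,w')+(w,L_\xi w')=2(D_\xi w,w')\quad\text{for }w,w'\in H^1.
\end{equation}

A \emph{flow} on $[0,\tau]$ with force $F\in L^2(0,\tau;L^2(\R^3))$ is a pair $(w,E)$, where $w\in C_w([0,\tau];H)\cap L^2(0,\tau;H^1)$, $E$ is absolutely continuous, and
\begin{equation}\label{flow}
\partial_tw=\Delta w-B(w)+\Ler F,\qquad E'=(F,w)-\norm{\nabla w}^2,\qquad E\geq\tfrac12\norm w^2.
\end{equation}
As for energy-variational solutions \cite{EL}, the auxiliary energy $E$ may exceed the kinetic energy. The advantage is that flows can be restricted to any subinterval and are stable under weak limits.

Let $\zeta(t)\in\Dl$ be smooth in time with fixed compact support. Testing the equation with $\zeta$ shows that the \emph{shifted} pair
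\begin{equation}\label{shift}
\tilde w\coloneqq w-\zeta,\qquad\tilde E\coloneqq E-(w,\zeta)+\tfrac12\norm\zeta^2
\end{equation}
is a flow with force $F-(\partial_t\zeta-\Delta\zeta+\zeta\cdot\nabla\zeta)-L_\zeta\tilde w$.

\subsection{Realizable maps}

Let $|w|_*^2\coloneqq\sum_j2^{-j}(w,\phi_j)^2$ for an orthonormal basis $(\phi_j)$ of $H$. This norm metrizes the weak topology on balls. We call $\Phi:H\to H$ \emph{admissible} if $\Phi-{\rm Id}$ takes weakly convergent sequences to strongly convergent ones. Then both $\Phi$ and
\[
d_\Phi(w)\coloneqq\tfrac12\norm{\Phi(w)}^2-\tfrac12\norm w^2
\]
are uniformly continuous on balls with respect to $|\cdot|_*$.

A force $g\in C_c^\infty((0,\tau)\times\R^3)$ \emph{performs $\Phi$ with tolerance $\delta$ below the level $R$} if $\tau\le\delta$ and \emph{every} flow with force $g$ and $E(0)\le R$ satisfies
\begin{equation}\label{perf}
|w(\tau)-\Phi(w(0))|_*\le\delta,\qquad E(\tau)\le E(0)+d_\Phi(w(0))+\delta.
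\end{equation}
An admissible map is \emph{realizable} if such a force exists for all $R,\delta>0$. By weak compactness, it suffices to find forces $g_n$ on intervals $[0,\tau_n]$, $\tau_n\to0$, such that along every subsequence, and for all corresponding flows,
\begin{multline}\label{seq}
w_n(0)\wc z_0,\quad E_n(0)\to E_0\\
\Longrightarrow\quad w_n(\tau_n)\wc\Phi(z_0),\quad\limsup E_n(\tau_n)\le E_0+d_\Phi(z_0).
\end{multline}

\section{Main result: failure of causal and variational selection}\label{sec:main}

\begin{theorem}\label{T}
Let $\Omega\subset\R^3$ be open, $0\in\Omega$. There exists a random force $f_\omega\in C^\infty((0,\infty)\times\Omega;\R^3)$, vanishing outside a fixed compact subset of $[0,\infty)\times\Omega$ and satisfying
\begin{equation}\label{size}
|f_\omega(t,x)|\le Ct^{-3/2}\,\mathbf 1_{\{|x|^2\le Ct\}}
\end{equation}
with a deterministic constant $C$, which has the following properties.
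\begin{itemize}
\item[(a)] Let $u_\omega$ be a causal rule. Then, for almost every $\omega$, there is no $T>0$ such that $u_\omega$ is a Leray-Hopf solution of \eqref{NS} on $[0,T]$ with force $f_\omega$.
\item[(b)] Let $(u^j_\omega)_{j\in\N}$ be a sequence of causal rules. Then, for almost every $\omega$, there is no $T>0$ such that $u^j_\omega$ converges in the sense of distributions on $(0,T)\times\Omega$ to such a solution.
\item[(c)] Assume \eqref{H}. For every $\omega$, the functionals $I_\eps$ with force $f_\omega$ have minimizers, and these converge to Leray-Hopf solutions along subsequences. However, let $\eps_j\to0_+$ be any given sequence. Then, for almost every $\omega$, no choice of minimizers of $I_{\eps_j}$ converges in the sense of distributions on any $(0,T)\times\Omega$.
\end{itemize}
\end{theorem}

Some comments are in order before the proof.

(i) By \eqref{size}, $f_\omega\in L^1(0,\infty;L^2)\cap L^2(0,\infty;L^{6/5})$, so Leray-Hopf solutions exist for every $\omega$ under the usual boundary conditions. Part (a) says that none of them is adapted to the force. In probabilistic terms, the equation has no strong Leray-Hopf solution, on any time interval.

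(ii) Part (b) applies to Leray's mollification, to hyperviscosity, and to Galerkin schemes. Their limit points are Leray-Hopf solutions, so these schemes almost surely do not converge at all. Passing to a subsequence in advance does not help. Given countably many schemes, a single deterministic force defeats all of them.

(iii) By (c), the Navier-Stokes analogue of De Giorgi's conjecture is false in its original form, which asks for convergence of the whole family. Part (c) also gives a new proof of the non-uniqueness theorem of \cite{ABC,ABC2}, without spectral analysis and for all boundary conditions covered by \eqref{H}.

(iv) A regularization with its own source of randomness can produce a solution, but the randomness then survives. Suppose that $u$ is a random Leray-Hopf solution on a larger probability space, and that $(\omega_k)_{k\le n}$ is independent of $(u|_{[0,t_n]},\omega_{>n})$ for every $n$. The proof of Lemma~\ref{Ltsi} shows that, for large $n$, the sign of $y_n$ is a fair coin independent of the \emph{entire} force.

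(v) The bound \eqref{size} is invariant under the Navier-Stokes scaling, like the force in \cite{ABC}. Our force does not belong to $L^2(0,\infty;L^2)$, the class assumed in \cite{BS}. Lemma~\ref{Lwide} checks that the arguments of \cite{BS} cover it. We make no claim for forces that are smooth up to $t=0$, for $f=0$, or for non-Newtonian fluids.

\section{Proof of the main result}\label{sec:proof}

In Sections~\ref{s1}--\ref{s4} we build a single stage in $\R^3$. In Section~\ref{s5} we chain the stages in $\Omega$ and obtain \eqref{rec}. The last two subsections derive the theorem from \eqref{rec}.

\subsection{Strong forces acting for short times}\label{s1}

\begin{lemma}\label{Lshort}
Let $X$ be a compact linear operator on $H$, and let $b\in\Dl$, $\tau_n\to0_+$, $\mu_n\to0$, and $g_n\to g$ in $L^2(0,1;H)$. Let $(w_n,E_n)$ be flows on $[0,\tau_n]$ with forces
\[
\tau_n^{-1}\big(Xw_n+\mu_nL_bw_n+g_n(t/\tau_n)\big),
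\]
and assume $w_n(0)\wc z_0$, $E_n(0)\to E_0$. If $z'=Xz+g$ and $z(0)=z_0$, then
\[
w_n(\tau_n)\wc z(1),\qquad\limsup E_n(\tau_n)\le E_0+\tfrac12\norm{z(1)}^2-\tfrac12\norm{z_0}^2.
\]
\end{lemma}

\begin{proof}
Use the time $s=t/\tau_n$. By \eqref{sym} and \eqref{flow},
\[
\partial_sE_n\le(Xw_n+g_n,w_n)+C|\mu_n|E_n,
\]
so $E_n$ is bounded by Gronwall's lemma. Since $\norm{B(w)}_{H^{-3}}\le C\norm w^2$, it follows that $\partial_sw_n-Xw_n-g_n\to0$ in $L^\infty(0,1;H^{-3})$. Hence $w_n\to z$ in $C_w([0,1];H)$. As $X$ is compact, $\int_0^1(Xw_n+g_n,w_n)\to\int_0^1(z',z)$.
\end{proof}

\begin{lemma}\label{Lclos}
The class of realizable maps contains all translations. It is closed under composition and under uniform convergence, in norm, on balls. The set $\g$ of compact operators $X$ on $H$ such that $e^{tX}$ is realizable for all $t\in\R$ is a norm-closed Lie algebra.
\end{lemma}

\begin{proof}
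Closedness under limits is immediate from \eqref{perf}. Translations by elements of $\Dl$ are realizable by Lemma~\ref{Lshort} with $X=0$, and the others follow by density.

To realize $\Psi\circ\Phi$ below the level $R$, perform $\Phi$ below $R$, and then $\Psi$ below $R+1+\sup\{d_\Phi(w):\norm w^2\le2R\}$. The errors vanish with the tolerances, because $\Psi$ and $d_\Psi$ are uniformly continuous on balls and $d_{\Psi\circ\Phi}=d_\Phi+d_\Psi\circ\Phi$.

The last claim follows from the norm limits $(e^{X/k}e^{Y/k})^k\to e^{X+Y}$ and $(e^{X/k}e^{Y/k}e^{-X/k}e^{-Y/k})^{k^2}\to e^{[X,Y]}$.
\end{proof}

\subsection{Averaging}\label{s2}

Outside the support of $\xi\in\Dl$, the field $L_\xi w$ is a pressure gradient:
\begin{equation}\label{far}
L_\xi w(x)=\int\Nl(x-y)\,(\xi\odot w)(y)\dd y,\qquad\Nl(x)M\coloneqq\sum_{i,j}M_{ij}\nabla\partial_i\partial_j\frac1{4\pi|x|}.
\end{equation}
Therefore, if $\xi,\eta\in\Dl$ have disjoint supports, then $L_\eta L_\xi$ and $L_\xi L_\eta$ extend to compact operators on $H$.

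\begin{lemma}\label{Lav}
If $\xi,\eta\in\Dl$ have disjoint supports, then $X\coloneqq[L_\eta,L_\xi]\in\g$.
\end{lemma}

\begin{proof}
Since $X$ is linear in $\eta$, it suffices to realize $e^X$. Fix $\tau>0$ and $\alpha,\beta\in C_c^\infty(0,\tau)$ with $\int_0^\tau\alpha\beta'=1$, and extend $\alpha,\beta$ periodically. Put
\[
\Xi\coloneqq\alpha\xi+\beta\eta,\qquad Q\coloneqq L_\Xi,\qquad S\coloneqq D_\Xi .
\]
With a bar denoting the mean over a period, we have $\overline{QQ'}=-X/\tau$ and $\overline{(Qw,Q'w)}=0$. By \eqref{sym}, first for $w\in H^2$ and then by density for $w\in H^1$,
\begin{equation}\label{mean}
-2\,\overline{(Sw,Q'w)}=-\overline{(Qw,Q'w)}-\overline{(w,QQ'w)}=\tau^{-1}(Xw,w).
\end{equation}

For $n\in\N$ let $\zeta_n(t)\coloneqq\sqrt n\,\Xi'(nt)$ and
\[
g_n\coloneqq\partial_t\zeta_n-\Delta\zeta_n+\zeta_n\cdot\nabla\zeta_n\in C_c^\infty((0,\tau)\times\R^3).
\]
Take any flows with forces $g_n$ and bounded initial energies, and shift them by $\zeta_n$ as in \eqref{shift}. This does not change them at $t=0$ and $t=\tau$. The shifted flows $(w_n,E_n)$ satisfy
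\[
\partial_tw_n=\Delta w_n-B(w_n)-\sqrt n\,Q'w_n,\qquad E_n'=-\norm{\nabla w_n}^2-\sqrt n\,(S'w_n,w_n),
\]
where $Q,Q',S,S'$ are evaluated at $nt$. Constants below may depend on $\tau$, but not on $n$.

\emph{Uniform bounds.} Let $J$ be the convolution with an even mollifier of width $n^{-2/3}$, so that
\[
\norm{w-Jw}\le Cn^{-2/3}\norm{\nabla w},\qquad\norm{Jw}_{L^\infty}\le Cn^{1/3}\norm w_{H^1}.
\]
Set $\psi_n\coloneqq JSJw_n$ and $\mathcal E_n\coloneqq E_n+n^{-1/2}(\psi_n,w_n)$. Then $|\mathcal E_n-E_n|\le Cn^{-1/2}E_n$. Since $Jw_n\in W^{1,2}(0,\tau;H)$, we may differentiate:
\begin{equation}\label{mod}
\mathcal E_n'=-\norm{\nabla w_n}^2-2(\psi_n,Q'w_n)+r_n,
\end{equation}
where
\[
r_n=\sqrt n\big((S'Jw_n,Jw_n)-(S'w_n,w_n)\big)+2n^{-1/2}\big\langle\Delta w_n-B(w_n),\psi_n\big\rangle.
\]
The properties of $J$ and the bound $|\langle B(w),\psi\rangle|\le\norm w\norm{\nabla w}\norm\psi_{L^\infty}$ give
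\[
|r_n|\le Cn^{-1/6}(1+\norm{w_n})\norm{w_n}_{H^1}^2,\qquad|(\psi_n,Q'w_n)|\le C\norm{w_n}\norm{w_n}_{H^1}.
\]
Hence, for large $n$ and as long as $E_n\le n^{1/6}$, we have $\mathcal E_n'\le-\frac12\norm{\nabla w_n}^2+C\mathcal E_n$. By Gronwall's lemma and the continuity of $E_n$, the functions $E_n$ are bounded on $[0,\tau]$ and $w_n$ is bounded in $L^2(0,\tau;H^1)$, uniformly for large $n$. In particular $r_n\to0$ in $L^1(0,\tau)$.

\emph{The limit.} In $L^\infty(0,\tau;H^{-4})$ we have
\begin{equation}\label{corr}
\partial_t\big(w_n+n^{-1/2}Qw_n\big)=\Delta w_n-B(w_n)-QQ'w_n+O(n^{-1/2}).
\end{equation}
Thus, along a subsequence, $E_n(0)\to E_0$ and $w_n\to w$ in $C_w([0,\tau];H)$. By the bound in $L^2(0,\tau;H^1)$, the convergence is strong in $L^2(0,\tau;L^2_{\rm loc})$. For every continuous periodic function $\gamma$, it follows that $\gamma(nt)w_n\wc\bar\gamma w$ in $L^2(0,\tau;H^1)$. So \eqref{corr} yields
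\[
\partial_tw=\Delta w-B(w)+\tau^{-1}Xw.
\]
Moreover, $JD_\xi Jw_n\to D_\xi w$ strongly in $L^2(0,\tau;H)$, because $\xi$ has compact support, and likewise for $\eta$. Expanding $(\psi_n,Q'w_n)$ into four terms and using \eqref{mean}, we obtain from \eqref{mod}, for every $t$,
\[
\tfrac12\norm{w(t)}^2\le\limsup E_n(t)\le E(t)\coloneqq E_0+\int_0^t\big(\tau^{-1}(Xw,w)-\norm{\nabla w}^2\big).
\]
Hence $(w,E)$ is a flow with force $\tau^{-1}Xw$.

Now let $R,\delta>0$. By Lemma~\ref{Lshort} there is $\tau\le\delta$ such that all flows with force $\tau^{-1}Xw$ and $E(0)\le R$ satisfy \eqref{perf} for $\Phi=e^X$, with $\delta/2$ in place of $\delta$. The compactness just proved shows that, for this $\tau$ and large $n$, the force $g_n$ performs $e^X$ with tolerance $\delta$ below $R$.
\end{proof}

No local energy inequality and no regularity of the flows were used. The mollifier $J$ allows us to differentiate the corrector, and the dissipation absorbs the error.

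\subsection{Linear feedback}\label{s3}

\begin{lemma}\label{Llie}
The Lie algebra $\g$ contains every compact operator on $H$.
\end{lemma}

\begin{proof}
For $\xi\in\Dl$ define the linear maps
\[
m_\xi:H\to\R^{3\times3}_{\rm sym},\quad m_\xi w\coloneqq\int\xi\odot w,\qquad\quad r_\xi:\R^3\to H,\quad r_\xi c\coloneqq c\cdot\nabla\xi.
\]
Fix a unit vector $e$ and let $T_\lambda$ be the translation by $\lambda e$. The kernel in \eqref{far} is odd and homogeneous of degree $-4$. We write $\Nl\coloneqq\Nl(e)$, so that
\begin{equation}\label{Ne}
\Nl M=\tfrac3{4\pi}\big(2Me+(\tr M)e-5(e\cdot Me)e\big).
\end{equation}

\emph{Step 1.} Let $\xi,\eta\in\Dl$ be arbitrary. By Lemma~\ref{Lav}, $X_\lambda\coloneqq\lambda^4[L_{T_\lambda\eta},L_\xi]\in\g$ for large $\lambda$. On the support of $T_\lambda\eta$, the field $\lambda^4L_\xi w$ differs in $C^1$ from the constant $\Nl m_\xi w$ by $O(\norm w/\lambda)$. Also, $L_\eta c=r_\eta c$ for constants $c$. Treating the other product in the same way, we get in operator norm
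\[
X_\lambda=T_\lambda r_\eta\Nl m_\xi+r_\xi\Nl m_\eta T_{-\lambda}+O(\lambda^{-1}).
\]
Let $X_\lambda'$ correspond to another pair $\xi',\eta'$. Integration by parts shows that $A\coloneqq m_\eta r_{\eta'}=-m_{\eta'}r_\eta$. Products involving $m_\xi T_\lambda r_{\eta'}$ and the like vanish for large $\lambda$. Hence
\[
[X_\lambda,X'_\lambda]=Y+T_\lambda Y'T_{-\lambda}+O(\lambda^{-1}),
\]
where $Y'$ is an integral operator with a fixed smooth compactly supported kernel, and
\begin{equation}\label{Y}
Y=r_\xi\Lambda\Nl m_{\xi'}+r_{\xi'}\Lambda\Nl m_\xi,\qquad\Lambda\coloneqq\Nl A\in\R^{3\times3}.
\end{equation}
The mean of $T_\lambda Y'T_{-\lambda}$ over $k$ widely separated values of $\lambda$ has norm $O(1/k)$. Therefore $Y\in\g$.

\emph{Step 2.} We claim that the matrices $\Lambda$ span $\R^{3\times3}$. Let $k\in\R^3\setminus\{0\}$, $a,b\perp k$, and $\chi\in C_c^\infty(\R^3)$. Choose $\eta,\eta'\in\Dl$ with leading terms $a\chi\cos(\mu k\cdot x)$ and $\mu^{-1}b\chi\sin(\mu k\cdot x)$, by taking the rotation of suitable potentials. As $\mu\to\infty$,
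\[
Ac\to\tfrac12\norm\chi^2(k\cdot c)\,a\odot b .
\]
So the span contains $\Nl(a\odot b)\otimes k$. Let $k$ be neither parallel nor orthogonal to $e$, and let $a,b$ be an orthonormal basis of $k^\perp$ with $b\perp e$. Then $0<|a\cdot e|<1$. By \eqref{Ne}, the vectors $\Nl(b\odot b)$, $\Nl(a\odot b)$, and $\Nl(a\odot a)$ are nonzero multiples of
\[
e,\qquad b,\qquad 2(a\cdot e)a+(1-5(a\cdot e)^2)e,
\]
which form a basis of $\R^3$. Since such $k$ span $\R^3$, the claim follows.

\emph{Step 3.} We may thus take $\Lambda=c\otimes b$ in \eqref{Y}, with any $c$ and any $b\perp e$. By \eqref{Ne}, $b\cdot\Nl m_\xi w=\frac3{2\pi}(M\xi,w)$, where $M=b\odot e$. As $e$ and $b$ vary, these matrices span all traceless symmetric ones. For every such $M$, $\g$ therefore contains
\[
w\mapsto(M\xi',w)\,c\cdot\nabla\xi+(M\xi,w)\,c\cdot\nabla\xi'.
\]
Given $\zeta\in\Dl$, take this operator for $(c,\xi')=(e_1,\partial_2\zeta)$ and subtract the one for $(c,\xi')=(e_2,\partial_1\zeta)$. The second terms cancel, and $\g$ contains
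\begin{equation}\label{Z}
w\mapsto(M\partial_2\zeta,w)\,\partial_1\xi-(M\partial_1\zeta,w)\,\partial_2\xi.
\end{equation}

Let a Hilbert-Schmidt operator on $H$ be orthogonal to all operators \eqref{Z}, and let $K(k,k')$ be the Fourier transform of its kernel. The columns of $K$ are orthogonal to $k$. Since $\Dl$ is dense in $H^1$, for almost every $(k,k')$ we have
\[
(k_1k_2'-k_2k_1')\ a\cdot K(k,k')Ma'=0
\]
for all $a\perp k$, $a'\perp k'$, and all traceless symmetric $M$. For real $a'\neq0$, the vector $Ma'$ is arbitrary. Hence $K=0$. So the operators \eqref{Z} span a dense subspace of the Hilbert-Schmidt operators, and thus of the compact ones.
\end{proof}

\subsection{Nonlinear feedback}\label{s4}

Fix $a\in\Dl$ with $\norm a=1$ and put $a'(x)\coloneqq\frac12a(x/2)$, so that $\norm{a'}^2=2$. Fix also $b\in\Dl$ with $\norm b=1$ and $B(b)\ne0$. Such a field exists, since otherwise all $L_\xi$ would vanish on $\Dl$ by polarization. Note that $B(b)\perp b$. Let $V\subset H$ be a four-dimensional subspace containing $a,a',b,B(b)$, and let $\pi$ be the orthogonal projection onto $V$. We identify a continuous map $\Phi:V\to V$ with the admissible map
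\[
w\mapsto w-\pi w+\Phi(\pi w).
\]
This identification respects composition.

\begin{lemma}\label{Lnon}
For every continuous $h:\R\to\R$, the map $v\mapsto h((v,a))\,a'$ of $V$ is realizable.
\end{lemma}

\begin{proof}
A linear map of $V$ with positive determinant is a product of exponentials. By Lemmas~\ref{Lclos} and~\ref{Llie}, all linear maps of $V$ with nonnegative determinant are therefore realizable. Among them is $\Pi v\coloneqq v-(v,b)b$.

\emph{Squaring.} Let $\ell$ be a linear functional on $V$ with $\ell(b)=0$, extended to $H$ by means of $\pi$. We claim that
\begin{equation}\label{sq}
v\mapsto\Pi v-\ell(v)^2B(b)
\end{equation}
is realizable. The $n$-th force consists of three parts. It first performs $v\mapsto v+n\ell(v)b$, then vanishes during a time $n^{-2}$, and finally performs $\Pi$. In the first and third parts the level is $n^3$, and the tolerance is so small, depending on $n$, that the resulting errors below are $o(1)$.

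Consider flows with $w_n(0)\wc z_0$ and $E_n(0)\to E_0$. Put $\ell_n\coloneqq\ell(w_n(0))$, and after the first part shift the flow by the constant field $\zeta=n\ell_nb$. By \eqref{perf} and \eqref{shift}, at that moment $\tilde E_n\le E_0+o(1)$ and $\tilde w_n\wc z_0$. During the second part, the shifted flow has the force
\[
n^2\big(n^{-1}\ell_n\Delta b-\ell_n^2B(b)-n^{-1}\ell_nL_b\tilde w_n\big).
\]
Lemma~\ref{Lshort} shows that, at the end of this part,
\[
\tilde w_n\wc z_1\coloneqq z_0-\ell(z_0)^2B(b),\qquad\limsup\tilde E_n\le E_0+\tfrac12\norm{z_1}^2-\tfrac12\norm{z_0}^2.
\]
In particular $E_n=O(n^2)$, which is below the level of the third part. Finally,
\[
\Pi w_n=\Pi\tilde w_n,\qquad E_n+d_\Pi(w_n)=E_n-\tfrac12(w_n,b)^2=\tilde E_n-\tfrac12(\tilde w_n,b)^2.
\]
After the third part the flows therefore converge weakly to $\Pi z_1$, and the upper limit of their energies is at most $E_0+\frac12\norm{\Pi z_1}^2-\frac12\norm{z_0}^2$. This is \eqref{seq} for the map \eqref{sq}.

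\emph{Polynomials.} Take a basis of $V$ whose last two elements are $b$ and $-B(b)$ and whose first two elements are orthogonal to $b$. In the corresponding coordinates, \eqref{sq} with $\ell(v)=v_1\pm v_2$ reads
\[
(v_1,v_2,v_3,v_4)\mapsto\big(v_1,v_2,0,v_4+(v_1\pm v_2)^2\big).
\]
Alternating these maps with singular linear maps, we produce
\[
(v_1,v_2,0,0)\mapsto(v_1,v_2,0,-(v_1+v_2)^2)\mapsto(v_1,v_2,0,-4v_1v_2)\mapsto(v_1,v_1v_2,0,0).
\]
Translations add a constant to the second coordinate. Start with $v\mapsto((v,a),0,0,0)$, apply Horner's scheme, and finish with $v\mapsto v_2a'$. This proves the lemma for polynomials $h$. The general case follows from the Weierstrass theorem and Lemma~\ref{Lclos}.
\end{proof}

From now on,
\[
h(y)\coloneqq\max\{-1,\min\{1,4y\}\},
\]
and $\chi\in C^\infty(\R)$ is positive on $(0,1)$, vanishes elsewhere, and has integral one. We can now build one stage.

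\begin{lemma}\label{Lgate}
For every $R>0$ there are $\tau>0$ and $g_{\pm1}\in C_c^\infty((\tau,2\tau)\times\R^3)$ with the following property. If $|\theta|\le\frac12$ and $\sigma=\pm1$, then every flow on $[0,2\tau]$ with $E(0)\le R$ and with force
\begin{equation}\label{gate}
g_{\theta,\sigma}\coloneqq\theta\,\tau^{-1}\chi(t/\tau)\,a+g_\sigma
\end{equation}
satisfies
\[
\big|\tfrac12(w(2\tau),a')-\sigma h\big((w(0),a)+\theta\big)\big|\le\tfrac18,\qquad E(2\tau)\le E(0)+\tfrac32.
\]
\end{lemma}

\begin{proof}
Let $\Phi_\sigma(v)\coloneqq\sigma h((v,a))a'$. Then, for $w\in H$,
\[
\tfrac12(\Phi_\sigma(w),a')=\sigma h((w,a)),\qquad d_{\Phi_\sigma}(w)\le1-\tfrac12(w,a)^2.
\]
Let $g_\sigma$ start at time $\tau$, perform $\Phi_\sigma$ with tolerance $\tau$ below the level $R+\sqrt{2R}+1$, and then vanish until time $2\tau$. We let $\tau\to0$; all errors are uniform in $\theta$ and in the flow. With $y\coloneqq(w(0),a)$, Lemma~\ref{Lshort} gives
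\[
(w(\tau),a)=y+\theta+o(1),\qquad E(\tau)\le E(0)+\theta y+\tfrac12\theta^2+o(1).
\]
So $E(\tau)$ is below the chosen level. Now apply \eqref{perf}, and Lemma~\ref{Lshort} with zero force on the remaining interval. We obtain $\frac12(w(2\tau),a')=\sigma h(y+\theta)+o(1)$ and $E(2\tau)\le E(0)-\frac12y^2+1+o(1)$.
\end{proof}

\subsection{Construction of the force}\label{s5}

A stage works only below its level $R$, while the energy that it may inject into an uncontrolled solution depends on $R$. To break this circle we alternate two types of stages.

Stages of type $1$ are given by Lemma~\ref{Lgate} with $R_1\coloneqq4$. Let $C_1$ bound their norms in $L^1(0,2\tau;L^2)$. Stages of type $2$ are given by Lemma~\ref{Lgate} with
\[
R_2\coloneqq\max\{4,(3C_1+1)^2\},
\]
and $C_2$ bounds their norms. Choose $m\in\N$ such that
\begin{equation}\label{m}
3\cdot2^{-m/2}C_2\le1,\qquad2^{-m}R_2\le2.
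\end{equation}
The $n$-th stage has type $i(n)=1$ if $\lfloor n/m\rfloor$ is odd, and type $i(n)=2$ otherwise. Let $2\tau_n$ be the duration and $g^n_{\theta,\sigma}$ the force \eqref{gate} of this type. We put $t_n\coloneqq\sum_{k>n}2\tau_k4^{-k}$, so that $t_n\simeq4^{-n}$, and
\begin{equation}\label{f}
f_\omega(t,x)\coloneqq8^n\,g^n_{\theta_n,\sigma_n}\big(4^n(t-t_n),2^nx\big)\quad\text{for }t\in[t_n,t_{n-1}],\ n>n_0.
\end{equation}
For $t\geq t_{n_0}$ we set $f_\omega=0$. If $n_0$ is large, then $f_\omega$ has the smoothness and the support stated in Theorem~\ref{T}, and it satisfies \eqref{size}. Its restriction to $(0,t_n)$ depends only on $\omega_{>n}$.

For a Leray-Hopf solution $u$ we define
\[
y_n(u)\coloneqq(u(t_n),a_n),\qquad a_n(x)\coloneqq4^na(2^nx).
\]

\begin{prop}\label{Prec}
If $n_0$ is large enough, then for every $\omega$ and every Leray-Hopf solution $u$ on $[0,T]$ with force $f_\omega$, the numbers $y_n=y_n(u)$ satisfy \eqref{rec} for all $n>n_0$ with $t_{n-1}\le T$.
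\end{prop}

\begin{proof}
Let $e_n\coloneqq2^nE(t_n)$, with $E$ from \eqref{EI}.

\emph{Step 1.} We claim that, for $n_0$ large and $n>n_0$,
\begin{equation}\label{step}
e_n\le R_{i(n)}\quad\Longrightarrow\quad\text{\eqref{rec} holds and }\ e_{n-1}\le\tfrac12e_n+1.
\end{equation}
Otherwise there are counterexamples with $n\to\infty$, all of the same type and with the same $\sigma_n=\sigma$, and with $\theta_n\to\theta$. For $t\in[0,2\tau]$ set
\[
w_n(t,x)\coloneqq2^{-n}u(t_n+4^{-n}t,2^{-n}x),\qquad E_n(t)\coloneqq2^nE(t_n+4^{-n}t),
\]
and extend $w_n$ by zero outside $2^n\Omega$. In $2^n\Omega$, the field $w_n$ solves the Navier-Stokes equations with force $g_{\theta_n,\sigma}$. Moreover,
\begin{gather*}
E_n'=(g_{\theta_n,\sigma},w_n)-2\norm{\D w_n}^2_{L^2(2^n\Omega)},\qquad E_n\geq\tfrac12\norm{w_n}^2,\\
(w_n(0),a)=y_n,\quad\tfrac12(w_n(2\tau),a')=y_{n-1},\quad E_n(0)=e_n,\quad E_n(2\tau)=2e_{n-1}.
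\end{gather*}
Thus $w_n$ is bounded in $L^\infty(0,2\tau;L^2)$ and, by Korn's inequality on balls, in $L^2(0,2\tau;W^{1,2}_{\rm loc})$. For $\phi\in\Dl$, the functions $(w_n,\phi)$ are uniformly Lipschitz for large $n$. Every weak limit of a sequence $w_n(s_n)$ is solenoidal in $\R^3$, and is therefore determined by testing with $\Dl$. Hence a subsequence converges to some $w$ in $C_w([0,2\tau];L^2(\R^3))$, and then strongly in $L^2(0,2\tau;L^2_{\rm loc})$.

The limit solves the equation with force $g_{\theta,\sigma}$, and $2\norm{\D w}^2=\norm{\nabla w}^2$. Define its energy by \eqref{flow}, starting from $\lim e_n$. By lower semicontinuity, this energy is at least $\limsup E_n\geq\frac12\norm w^2$. So we have obtained a flow. Lemma~\ref{Lgate} now gives \eqref{rec} and $2e_{n-1}\le e_n+2$ for large $n$, a contradiction.

\emph{Step 2.} By \eqref{EI}, $E'\le\norm{f_\omega}\sqrt{2E}$, and so $\sqrt{2E(t)}\le\int_0^t\norm{f_\omega}$. The $k$-th stage contributes at most $2^{-k/2}C_{i(k)}$ to this integral. Hence
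\[
\sqrt{2e_n}\le\sum_{k>n}2^{(n-k)/2}C_{i(k)}.
\]
Suppose that a block of stages of type $2$ starts at $t_n$. The stages $n+1,\dots,n+m$ are then of type $1$, and \eqref{m} gives
\[
\sqrt{2e_n}\le3C_1+3\cdot2^{-m/2}C_2\le3C_1+1 .
\]
Thus $e_n\le R_2$. By \eqref{step}, the energy stays below $R_2$ throughout this block, and at its end it is at most $2+2^{-m}R_2\le4=R_1$. Again by \eqref{step}, it stays below $R_1$ throughout the following block of type $1$. So the hypothesis of \eqref{step} holds at every stage.
\end{proof}

The factor $\frac12$ in \eqref{step} expresses the supercriticality of the energy in three dimensions. It is what makes the part of the flow that we do not control harmless.

\subsection{Causal rules}\label{s6}

The next lemma is a variant of Tsirelson's argument \cite{Tsi,Yor}. We allow a monotone dependence on $\theta_n$, which is needed for the WIDE minimizers.

\begin{lemma}\label{Ltsi}
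For $n\geq N$, let $Y_n$ be a measurable function of $(\theta_n,\omega_{>n})$ with values in $[-\infty,\infty]$ which is nondecreasing in $\theta_n$. Then the event $A$ that all $Y_n$ are finite and satisfy \eqref{rec} for every $n>N$ has probability zero.
\end{lemma}

\begin{proof}
Let $U_n\coloneqq\{|Y_n+\theta_n|<\frac14\}$. By monotonicity, $\Prob(U_n\mid\omega_{>n})\le\frac12$. The events $U_k$ with $k>n$ are determined by $\omega_{>n}$, and so $\Prob(\bigcap_{k\geq n}U_k)=0$.

On $A\setminus U_{n+1}$, \eqref{rec} gives $|Y_n|\geq\frac34$, which excludes $U_n$. Hence $A\cap U_n\subset\bigcap_{k\geq n}U_k$. Almost surely on $A$, therefore, no $U_n$ occurs and $|Y_n|\geq\frac34$ for all $n$.

Let $s_n\coloneqq1$ if $Y_n\geq0$, and $s_n\coloneqq-1$ otherwise. Almost surely on $A$ we have $h(Y_n+\theta_n)=s_n$, and thus $s_{n-1}=\sigma_ns_n$. It follows that
\[
s_N=Z_n\coloneqq\sigma_{N+1}\cdots\sigma_n\,s_n\quad\text{a.s.\ on }A,\text{ for all }n>N.
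\]
Since $s_n$ does not depend on $\sigma_n$, the variable $Z_n$ is odd in $\sigma_n$. So it is orthogonal to all functions of $(\omega_k)_{k<n}$, and $Z_n\wc0$ in $L^2(\Prob)$. Consequently $\Prob(A)=\Ex[\mathbf 1_As_NZ_n]\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}\,{\rm(a)} and {\rm(b)}]
Part (a) is the case of a constant sequence in (b). For $n>n_0$ let $\psi_{n,l}\in C_c^\infty(0,t_n)$ be nonnegative with integral one and concentrate at $t_n$ as $l\to\infty$. Put
\[
Y_n(\omega)\coloneqq\limsup_{l\to\infty}\ \limsup_{j\to\infty}\ \langle u^j_\omega,\psi_{n,l}\,a_n\rangle.
\]
By causality, $Y_n$ is a measurable function of $\omega_{>n}$. Suppose that $u^j_\omega$ converges on $(0,T)\times\Omega$ to a Leray-Hopf solution $u$, and choose $N>n_0$ with $t_N<T$. By the weak continuity of $u$, we have $Y_n(\omega)=y_n(u)$ for $n\geq N$. By Proposition~\ref{Prec}, $\omega$ lies in the null set of Lemma~\ref{Ltsi}. It remains to take the union over $N$.
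\end{proof}

\subsection{The WIDE minimizers}\label{s7}

We first record the convergence result of \cite{BS} in the form that we need.

\begin{lemma}\label{Lwide}
Assume \eqref{H} and let $f\in L^2(0,\infty;L^{6/5}(\Omega))$. Then $I_\eps$ has minimizers, and each of them satisfies
\begin{equation}\label{bd}
\norm v_{L^\infty(0,\infty;L^2)}+\norm v_{L^2(0,\infty;W^{1,2})}\le C\norm f_{L^2(0,\infty;L^{6/5})},
\end{equation}
with $C$ independent of $\eps$. Every sequence of minimizers with $\eps\to0_+$ has a subsequence which converges in $C_w([0,T];L^2)$, for all $T$, to a Leray-Hopf solution.
\end{lemma}

\begin{proof}
Write $\mathring v\coloneqq\partial_tv+\rot v\times v$. The existence of minimizers and the Euler-Lagrange equation
\begin{multline}\label{EL}
\int_0^\infty e^{-t/\eps}\Big(\eps(\mathring v,\partial_t\varphi+\rot v\times\varphi+\rot\varphi\times v)+2(\D v,\D\varphi)\\
+\rho\int_{\Gn}v\cdot\varphi+\eps\Sl'(v)\varphi-(f,\varphi)\Big)=0,
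\end{multline}
for all variations $\varphi$ of finite weighted norm with $\varphi(0)=0$, are \cite[Lemmas~2 and~3]{BS}. In their proofs the force enters only through a bound by the $W^{1,2}$ norm of the velocity, and here $|(f,v)|\le C\norm f_{6/5}\norm v_{1,2}$.

As in \cite[Lemma~4]{BS}, take $\varphi=(e^{\min\{t,T\}/\eps}-1)v$, and put $\vartheta\coloneqq e^{-t/\eps}(e^{\min\{t,T\}/\eps}-1)$. This gives
\begin{equation}\label{en}
\tfrac12\norm{v(T)}^2+\int_0^\infty\vartheta\Big(2\norm{\D v}^2+\rho\int_{\Gn}|v|^2+\eps\mathcal R\Big)=\int_0^\infty\vartheta\,(f,v),
\end{equation}
where
\[
\mathcal R=\norm{\partial_tv+\tfrac32\rot v\times v}^2-\tfrac14\norm{\rot v\times v}^2+\kappa_4[v]_4^4+\kappa_q[v]_q^q.
\]
Since $\norm{\rot v\times v}^2\le\norm v_{1,4}^4\le c_4[v]_4^4$ and $\kappa_4>c_4/4$, we have
\[
\mathcal R\geq c\big(\norm{\mathring v}^2+\norm v_{1,4}^4+\norm v_{1,q}^q\big).
\]
Note that $0\le\vartheta\le1$, and $\vartheta\geq1-e^{-1}$ on $(\eps,T)$. On $(0,\eps)$ we use $I_\eps(v)\le I_\eps(0)=0$ instead. We obtain \eqref{bd}, together with a uniform bound on $\eps\int_0^\infty(\norm{\mathring v}^2+\norm v_{1,4}^4+\norm v_{1,q}^q)$.

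By these bounds, \eqref{EL} reads $\mathring v-\eps\partial_t\mathring v=G_\eps$ in $(V^q)'$. Here $G_\eps$ consists of the force, the viscous and friction terms, which are bounded in $L^2(0,\infty;(V^q)')$, and a remainder which tends to zero in $(L^{4/3}+L^{q'})(0,\infty;(V^q)')$. Hence
\[
\mathring v(t)=\eps^{-1}\int_t^\infty e^{(t-s)/\eps}G_\eps(s)\dd s.
\]
As $\rot v\times v$ is bounded in $L^2(0,\infty;L^1)$, the derivative $\partial_tv$ is bounded in $L^{q'}(0,T;(V^q)')$. A subsequence therefore converges in $C_w([0,T];L^2)$ and strongly in $L^2((0,T)\times\Omega)$, and the limit solves the momentum equation. Since $\vartheta\to\mathbf 1_{(0,T)}$, the inequality \eqref{EI} follows from \eqref{en}.
\end{proof}

The dependence of a minimizer on the future is exponentially small at the level of the functional. It could still be decisive if several minimizers competed. The next proof rules this out, for almost every $\theta_n$, by the concavity of the minimal value with respect to the force.

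\begin{proof}[Proof of Theorem~\ref{T}\,{\rm(c)}]
The first assertion is Lemma~\ref{Lwide}. Let $W_j(f)\coloneqq-\min I_{\eps_j}$, regarded as a function of the force. It is convex, being a supremum of affine functions. By \eqref{bd} it is locally Lipschitz in $L^2(0,\infty;L^{6/5})$. If $f$ and $\tilde f$ lie in a bounded set of this space and agree on $(0,t')$, then inserting the minimizer of each functional into the other gives
\begin{equation}\label{fut}
|W_j(f)-W_j(\tilde f)|\le Ce^{-t'/\eps_j}.
\end{equation}

Fix $n>n_0$ and put $t_n'\coloneqq t_n+4^{-n}\tau_n$. By \eqref{gate} and \eqref{f}, on $(t_n,t_n')$ the force equals $\theta_n\chi_n(t)a_n$. The function $\chi_n$ is deterministic, positive on this interval, and zero elsewhere. Let $M_j\coloneqq\int e^{-t/\eps_j}\chi_n\dd t$. The probability densities $M_j^{-1}e^{-t/\eps_j}\chi_n$ concentrate at $t_n$, and
\begin{equation}\label{M}
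e^{-t_n'/\eps_j}/M_j\to0.
\end{equation}
For $\theta\in\R$ define
\[
\Psi_j(\theta,\omega_{>n})\coloneqq M_j^{-1}W_j\big(f_\omega\mathbf 1_{(0,t_n)}+\theta\chi_na_n\big),\qquad Y_n(\theta,\omega_{>n})\coloneqq\limsup_{j\to\infty}\partial_\theta^+\Psi_j.
\]
Each $\Psi_j$ is convex in $\theta$. So $Y_n$ is measurable and nondecreasing in $\theta$. By Fubini's theorem, for almost every $\omega$ and all $n$, the point $\theta_n$ is a continuity point of $Y_n(\cdot,\omega_{>n})$.

Take such an $\omega$, and suppose that some minimizers $v_j$ of $I_{\eps_j}$ converge in the sense of distributions on $(0,T)\times\Omega$. By Lemma~\ref{Lwide}, they converge in $C_w([0,T];L^2)$ to a Leray-Hopf solution $u$. Choose $N>n_0$ with $t_N<T$. For $n\geq N$,
\[
x_j\coloneqq M_j^{-1}\int e^{-t/\eps_j}\chi_n\,(v_j,a_n)\dd t\to y_n(u).
\]
Using $v_j$ as a competitor for the force $f_\omega+d\chi_na_n$, $d\in\R$, gives
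\[
W_j(f_\omega+d\chi_na_n)\geq W_j(f_\omega)+d\,M_jx_j.
\]
By \eqref{fut} and \eqref{M}, we may switch off both forces after time $t_n'$ and obtain
\[
\Psi_j(\theta_n+d,\omega_{>n})-\Psi_j(\theta_n,\omega_{>n})\geq d\,y_n(u)-o(1).
\]
Convexity now yields
\[
Y_n(\theta_n-d,\omega_{>n})\le y_n(u)\le Y_n(\theta_n+d,\omega_{>n})\quad\text{for all }d>0.
\]
Hence $y_n(u)=Y_n(\theta_n,\omega_{>n})$ for all $n\geq N$. By Proposition~\ref{Prec}, $\omega$ lies in the null set of Lemma~\ref{Ltsi}. Taking the union over $N$ completes the proof.
\end{proof}

The last argument uses only the linear dependence of $I_\eps$ on the force, the exponential weight, and the conclusions of Lemma~\ref{Lwide}. It therefore applies to any other WIDE functional for which that lemma holds. No change of the stabilization can restore convergence within this class.

\end{document}
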